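\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}
\title{Asymptotic Stability of Trapped Solitons\\ without Spectral Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove that, for a generic potential in dimension 1, all orbitally stable nondegenerate solitons of the nonlinear Schr\"odinger equation are asymptotically stable in the energy space. The nonlinearity is any polynomial without a cubic term. No symmetry, no condition on internal modes or resonances, and no Fermi Golden Rule is assumed.

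\section{Introduction}
The subject of this paper is the equation
\begin{equation}\label{NLS}
i\psi_t=-\psi_{xx}+V_h\psi-f(|\psi|^2)\psi,\qquad V_h(x)=V(hx),
\end{equation}
on the line, a standard model for trapped condensates and for light beams in inhomogeneous media. Its localized solutions of the form $e^{i\lambda t}\phi^\lambda(x)$ are called \emph{solitons}. For small $h$, a family of solitons concentrates at each nondegenerate critical point of $V$. Those located at minima, the \emph{trapped solitons}, are orbitally stable when their mass increases with $\lambda$ (see \cite{FW,Oh,GSS}).

Gang and Sigal \cite{GS1} proved that trapped solitons are asymptotically stable in a local norm, under the following hypotheses. The potential and the initial condition are even, the perturbation is small in a weighted space, and $f$ is a polynomial vanishing to order at least four at the origin. Moreover, the linearized operator has
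\begin{enumerate}
\item[(SA)] no isolated eigenvalues besides those coming from the gauge symmetry and the broken translation symmetry,
\item[(SB)] no embedded eigenvalues,
\item[(SC)] no resonances at the thresholds.
\end{enumerate}

Our main result is that for a generic potential the evenness, the weights and all of (SA)--(SC) can be dropped, and that it suffices for $f$ to vanish to order two. One residual set of potentials serves for all such $f$, all $h>0$ and all $\lambda$. No frequencies are excluded. The theorem therefore covers those $\lambda$ at which a threshold is resonant, internal frequencies are commensurate, or a Fermi Golden Rule coefficient vanishes.

We derive this from a criterion valid for every potential. If asymptotic stability fails, then there is a \emph{formal breather}: a series in positive time frequencies which starts from the soliton, solves the complexified equation, and emits no radiation at any order. Under (SA)--(SC) there is no even formal breather, so the result of \cite{GS1} is recovered.

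The study of asymptotic stability goes back to Soffer and Weinstein \cite{SW} and to Buslaev and Perelman \cite{BP}. The mechanism by which internal modes lose energy, the nonlinear Fermi Golden Rule, was identified by Sigal \cite{Si}. Gang and Sigal \cite{GS2} removed the evenness by assuming this rule, and stated the expectation that for generic potentials and nonlinearities it holds at some order. The closest result to ours is due to Cuccagna \cite{Cu} (see also Mizumachi \cite{Mi}). He treats $H^1$ data and smooth $f$ with $f(0)=f'(0)=0$, and notes that a potential can be included. He assumes (SB), (SC), a nonresonance condition on the internal frequency, and the Fermi Golden Rule.

Lower powers have been reached for $V=0$ by Collot and Germain \cite{CG}, Martel \cite{Ma}, and Cuccagna and Maeda \cite{CM2}. In these works threshold resonances are absent, and either there is no internal mode or the Fermi Golden Rule holds. The resonance of the integrable cubic equation has been treated for weighted data; see Li \cite{Li} and the review \cite{Ge}.

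Our proof uses no estimates on the linearized propagator. It follows the compactness and rigidity scheme of Martel and Merle \cite{MM}. The compactness step uses Duhamel's formula in both time directions, as in Tao \cite{Tao}. Related decompositions into a free wave and a part with localized energy are due to Soffer and Stewart \cite{SS1,SS2}. In the rigidity step we continue a non-radiating solution to complex times until it leaves the soliton, and a formal breather appears in the limit. Its coefficients are akin to those of the refined profiles of \cite{CM1}. To exclude formal breathers we regard $V$ as a control in an ordinary differential equation in $x$. Here we adapt the idea of universal inputs of Sussmann \cite{Su} and Sontag \cite{So}, together with a transversality argument of the type found in \cite{He}.

Section \ref{s2} contains the assumptions and the results. In Section \ref{s3} we reduce the criterion to a rigidity theorem, using estimates on the free propagator proved in Appendix \ref{app}. The rigidity theorem is proved in Section \ref{s5}, after linear preliminaries in Section \ref{s4}. Section \ref{s6} deals with genericity.

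We write $\jb x=(1+x^2)^{1/2}$, $p=-i\partial_x$ and $D=i\partial_t$, so that $e^{-i\omega t}$ has frequency $\omega$. The $L^q$ norm is denoted by $\|\cdot\|_q$.

\section{Properties of (\ref{NLS}), Assumptions and Results}\label{s2}
\subsection{Hamiltonian Structure}
Throughout we assume:
\begin{enumerate}
\item[(f)] $f$ is a nonzero real polynomial and $f(0)=f'(0)=0$;
\item[(V)] $V$ is real and smooth, and $|V|+|V'|\le Ce^{-\alpha|x|}$ for some $\alpha>0$.
\end{enumerate}
Equation (\ref{NLS}) is locally well posed in $H^1$, with uniqueness in $L^\infty_tH^1$, and solutions bounded in $H^1$ are global \cite{Caz}. The mass $\|\psi\|_2^2$ is conserved, and so is the energy
$$H(\psi)=\frac12\int\Big(|\psi_x|^2+V_h|\psi|^2-\int_0^{|\psi|^2}f\Big)dx .$$

\subsection{Solitons and Their Stability}
A soliton of frequency $\lambda>0$ is a real function $0\ne\phi\in H^2$ with $L_-\phi=0$, where
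$$L_-=-\partial_x^2+\lambda+V_h-f(\phi^2),\qquad L_+=L_--2B,\qquad B=f'(\phi^2)\phi^2 .$$
If $L_+$ is invertible, then $\phi=\phi^\lambda$ lies on a smooth branch $\mu\mapsto\phi^\mu$. The functions $\phi^\mu$ and their derivatives in $\mu$ decay exponentially. We call $\phi$ \emph{nondegenerate} if, in addition, $\partial_\lambda\|\phi^\lambda\|_2^2\neq0$. In that case
\begin{equation}\label{dH}
\partial_\mu H(\phi^\mu)=-\tfrac\mu2\,\partial_\mu\|\phi^\mu\|_2^2\ne0\qquad\text{for $\mu$ near }\lambda .
\end{equation}
Let $d(\psi)=\inf_\gamma\|\psi-e^{i\gamma}\phi\|_{H^1}$. The soliton is \emph{orbitally stable} if $\sup_{t\ge0}d(\psi(t))\to0$ as $d(\psi(0))\to0$. This holds for a nondegenerate $\phi>0$ if $L_+$ has exactly one negative eigenvalue and $\partial_\lambda\|\phi^\lambda\|_2^2>0$ \cite{GSS}. The trapped solitons of \cite{GS1} are of this kind.

\subsection{Linearized Operator and Formal Breathers}
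If $\psi$ solves (\ref{NLS}), then $U=(u,v)=(e^{-i\lambda t}\psi,e^{i\lambda t}\bar\psi)$ solves
\begin{equation}\label{sys}
U_{xx}=(V_h+\Lambda)U-f(uv)U,\qquad \Lambda=\operatorname{diag}(\lambda-D,\lambda+D).
\end{equation}
We regard (\ref{sys}) as a system for two independent functions. Its linearization at $\Phi=(\phi,\phi)$ is $DZ=\mathcal HZ$, with
$$\mathcal H=\begin{pmatrix}L_--B&-B\\ B&-L_-+B\end{pmatrix}.$$
Suppose that $E\ge0$, that $Y=O(\jb x^{1/8})$, and that $(\mathcal H-E)Y$ decays exponentially. By variation of constants, near $\pm\infty$ and up to exponentially decaying terms, $Y$ equals
\begin{equation}\label{tails}
0\ \ (E<\lambda),\qquad (c_\pm,0)\ \ (E=\lambda),\qquad (c_\pm e^{ikx}+c'_\pm e^{-ikx},0)\ \ (E=\lambda+k^2>\lambda).
\end{equation}
We call $Y$ \emph{admissible at frequency $E$} if it is bounded and, in case $E\neq\lambda$, tends to zero at $\pm\infty$.

Let $\mathcal E$ be the set of $E>0$ for which $\mathcal HY=EY$ has a nonzero admissible solution. It consists of the positive eigenvalues, isolated or embedded, together with $\lambda$ if the threshold is resonant. This set is finite. Indeed, let $\mathcal W$ be the potential part of $\mathcal H$, and let $R_0(k)$ be the outgoing free resolvent at $\lambda+k^2$. An eigenfunction satisfies $Y=-R_0(k)\mathcal WY$. On $e^{a|x|}L^2$, with $a>0$ small, $R_0(k)\mathcal W$ is compact and meromorphic near $i[0,\sqrt\lambda]\cup[0,\infty)$. It has a finite rank residue at $0$ and tends to zero as $k\to+\infty$. So the meromorphic Fredholm theorem applies.

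Let $\Sigma$ be the set of finite sums of elements of $\mathcal E$, including $0$. Its intersection with any bounded interval is finite.

\begin{definition}
A \emph{formal breather} at $\phi$ is a formal series $U=\sum_{E\in\Sigma}e^{-iEt}U_E(x)$ solving (\ref{sys}), such that $U_0=\Phi$, each $U_E=(u_E,v_E)$ is admissible at frequency $E$, and $U_E\ne0$ for some $E>0$.
\end{definition}

The coefficients satisfy $(\mathcal H-E)U_E=G_E$, where $G_E$ is a polynomial in the coefficients of lower frequency. Every monomial of $G_E$ contains a factor $v_{E'}$ with $0\le E'<E$. By (\ref{tails}) and induction, all $v_E$ and all $u_E$ with $E\neq\lambda$ decay exponentially, and $u_\lambda$ approaches constants exponentially fast. The first nonzero $U_E$ with $E>0$ solves $\mathcal HU_E=EU_E$.

\subsection{Main Theorems}
Let $\mathcal V$ be either of the following complete separable metric spaces:
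\begin{enumerate}
\item[(a)] the real smooth $V$ such that $e^{\alpha|x|}V^{(j)}(x)\to0$ at infinity for every $j$, with the seminorms $\|e^{\alpha|x|}V^{(j)}\|_\infty$;
\item[(b)] the real smooth $V$ which coincide with a given $V_0$ satisfying (V) outside a given bounded open interval $J$, with the $C^\infty$ topology.
\end{enumerate}
The interval in (b) may be arbitrarily short and far from the trap.

\begin{theorem}\label{main}
There is a residual set $\mathcal G\subset\mathcal V$ with the following property. Let $V\in\mathcal G$, let $f$ satisfy (f), let $h>0$, and let $\phi^\lambda$ be any nondegenerate, orbitally stable soliton of (\ref{NLS}). If $d(\psi(0))$ is small enough, then there are $\lambda_\infty$ near $\lambda$, $\psi_+\in H^1$ and a real function $\theta(t)$ such that
\begin{equation}\label{concl}
\psi(t)=e^{i\theta(t)}\phi^{\lambda_\infty}+e^{it\partial_x^2}\psi_++r(t),\qquad \lim_{t\to\infty}\big(\|r_x(t)\|_2+\|r(t)\|_\infty\big)=0 .
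\end{equation}
In particular, $\|\psi(t)-e^{i\theta(t)}\phi^{\lambda_\infty}\|_\infty\to0$.
\end{theorem}

This is an immediate consequence of the next two theorems.

\begin{theorem}\label{crit}
Assume (f) and (V). Let $\phi$ be a nondegenerate soliton at which there is no formal breather. Then there is $\delta>0$ such that every solution with $\sup_{t\ge0}d(\psi(t))\le\delta$ satisfies (\ref{concl}). If $V$, $\phi$ and $\psi$ are even, it suffices that there be no even formal breather.
\end{theorem}

\begin{theorem}\label{gen}
For $V$ in a residual subset of $\mathcal V$, there is no formal breather at any soliton of (\ref{NLS}), for any $h>0$ and any $f$ satisfying (f).
\end{theorem}

For even solitons, Theorems \ref{main} and \ref{gen} also hold within the class of even potentials, with no symmetry required of $\psi$; see Remark \ref{even}.

\begin{remark}
In the setting of \cite{GS1}, $\mathcal E$ consists of one eigenvalue, whose eigenfunction is odd. Hence there is no even formal breather. Theorem \ref{crit} then gives the main theorem of \cite{GS1}, for unweighted data and with convergence on the whole line. We read the exponential decay of $V$ assumed there as including $V'$.

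If $\mathcal E=\{\epsilon\}$ is a simple eigenvalue and $\lambda\notin\epsilon\mathbb N$, then $U_\epsilon$ determines $U_{2\epsilon},U_{3\epsilon},\dots$ in turn. Each $n\epsilon>\lambda$ imposes a solvability condition. The Fermi Golden Rule says that the first of these conditions fails. Theorem \ref{crit} needs only that one of them fails.
\end{remark}

\begin{remark}
We do not know whether $\mathcal G$ can be taken to be all of $\mathcal V$. We obtain no rate of convergence and do not claim that $\|r(t)\|_2\to0$. The case $f'(0)\ne0$ is not covered. For $f(s)=s$ and $V=0$, asymptotic stability in $H^1$ is false because of breathers; see \cite{Ge}.
\end{remark}

\section{Re-parametrization of $\psi(t)$ and Its Limit Points}\label{s3}
In Sections \ref{s3}--\ref{s5} we write $V$ for $V_h$. The constants $c,C>0$ do not depend on the small number $\delta$.

\subsection{Decomposition of $\psi(t)$}
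Let $d(\psi(t))\le\delta$ for $t\ge0$. The implicit function theorem gives $C^1$ functions $\theta,\mu$ such that
\begin{equation}\label{dec}
\psi=e^{i\theta}(\phi^\mu+\eta),\qquad \int\phi^\mu\Re\eta=\int\partial_\mu\phi^\mu\Im\eta=0,\qquad |\mu-\lambda|+\|\eta\|_{H^1}\le C\delta .
\end{equation}
Differentiating the orthogonality conditions, as in \cite[Section 4.1]{GS1}, gives
\begin{equation}\label{mod}
|\dot\theta-\mu|+|\dot\mu|\le C\|\jb x^{-1/4}\eta\|_\infty^2 .
\end{equation}
By (f) and (\ref{mod}), the function $g=e^{i\theta}\eta$ solves
\begin{equation}\label{geq}
ig_t+g_{xx}=F,\qquad |F|\le Ce^{-c|x|}\|\jb x^{-1/4}\eta\|_\infty+C|\eta|^5 .
\end{equation}

\subsection{Estimates of the Fluctuation}
Fix a smooth nondecreasing function $m$ with $m(k)=0$ for $k\le1$ and $m(k)=1$ for $k\ge2$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{free}
(i) Let $g\in C([0,T];L^2)$ solve $ig_t+g_{xx}=F_1+F_2$, where $\|g\|_{L^\infty L^2}+\|F_1\|_{L^1L^2}\le A$ and $|F_2|\le A\jb x^{-5/2}$. Then
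$$|g(t,x)|\le s(t)+CA|x|^{-1/2}\ \text{ a.e.},\qquad \|s\|_{L^4(0,T)}\le CA,$$
with an absolute constant $C$.

(ii) For $\epsilon>0$ and $R\ge0$,
$$\int_0^\infty\big\|1_{x>R}\,m(\pm p/\epsilon)e^{\pm isp^2}\jb x^{-2}\big\|_{L^2\to L^2}ds\le I(\epsilon,R):=\frac C{\epsilon(1+R)}+\frac C{\epsilon^2(1+\epsilon R)^3}.$$
\end{lemma}

\begin{proposition}\label{point}
If $\delta$ is small, then $|\eta(t,x)|\le S(t)+C\delta\jb x^{-1/2}$ with $\|S\|_{L^4(0,\infty)}\le C\delta$.
\end{proposition}
\begin{proof}
Let $S(t)=\sup_x(|\eta(t,x)|-C_0\delta\jb x^{-1/2})_+$, with $C_0$ to be chosen. This function is continuous, and
$$|\eta|^5\le16S^4|\eta|+32(C_0\delta)^5\jb x^{-5/2}.$$
Suppose that $\|S\|_{L^4(0,T)}\le1$ and $C_0^5\delta^4\le1$. By (\ref{geq}), Lemma \ref{free}(i) applies with $A=C\delta$. Using also $\|\eta\|_\infty\le C\delta$, we get $|\eta|\le s(t)+C_1\delta\jb x^{-1/2}$ with $\|s\|_{L^4(0,T)}\le C_1\delta$. Here $C_1$ does not depend on $C_0$ or $T$. Take $C_0=C_1$. Then $S\le s$, and continuity in $T$ completes the proof.
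\end{proof}

\begin{proposition}\label{tight}
There is $\psi_+\in H^1$ such that $b(t)=\psi(t)-e^{-itp^2}\psi_+$ satisfies, for $R\ge1$,
$$\limsup_{t\to\infty}\big(\|b_x\|_{L^2(|x|>R)}+\|1_{|p|>2R}\,b_x\|_2\big)\le CR^{-1/2}.$$
\end{proposition}
\begin{proof}
Let $G=(i\partial_t+\partial_x^2)\psi_x$. By Proposition \ref{point}, $|G|\le C(S^4+\jb x^{-2})(|\psi|+|\psi_x|)$. Hence $G=G_1+\jb x^{-2}G_2$, with $G_1\in L^1L^2$ and $\|G_2\|_{L^\infty L^2}\le C$.

If $\hat\varphi\in C_c^\infty(\R\setminus\{0\})$, then $\|\jb x^{-2}e^{-itp^2}\varphi\|_2=O(t^{-2})$, and so $\jb{e^{itp^2}\psi_x(t),\varphi}$ converges. Therefore $e^{itp^2}\psi(t)$ has a weak limit $\psi_+$ in $H^1$. For $t>T$ we have two representations, the first as a weak integral:
$$b_x(t)=i\int_0^\infty e^{isp^2}G(t+s)\,ds=e^{-i(t-T)p^2}b_x(T)-i\int_0^{t-T}e^{-isp^2}G(t-s)\,ds .$$
Apply $1_{x>R}m(p/\epsilon)$ to the first and $1_{x>R}m(-p/\epsilon)$ to the second. The operator $1_{x>R}m(-p/\epsilon)e^{-itp^2}$ tends to zero strongly as $t\to\infty$. Letting $t\to\infty$ and then $T\to\infty$, we get
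$$\limsup_{t\to\infty}\|1_{x>R}\,m(\pm p/\epsilon)b_x\|_2\le CI(\epsilon,R).$$
The same holds on $x<-R$. The remaining part of $b_x$ has frequencies $|p|\le2\epsilon$, so its norm is at most $C\epsilon$. The choice $\epsilon=R^{-1/2}$ bounds the first term in the proposition. The bound $I(R,0)\le C/R$ takes care of the second.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}
We call a solution of (\ref{NLS}) on $\R\times\R$ \emph{$\delta$-localized} if, for all $t\in\R$ and $R\ge1$, it satisfies (\ref{dec}) and
\begin{equation}\label{loc}
|\eta(t,x)|\le C\delta\jb x^{-1/2},\qquad \|\psi_x\|_{L^2(|x|>R)}+\|1_{|p|>2R}\,\psi_x\|_2\le CR^{-1/2},
\end{equation}
with the constants found above. The next theorem is proved in Section \ref{s5}.

\begin{theorem}\label{rigid}
If there is no formal breather at $\phi$ and $\delta$ is small, then every $\delta$-localized solution has $\eta\equiv0$. The same is true with solutions and formal breathers restricted to even ones.
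\end{theorem}

Let $t_n\to\infty$. Along a subsequence, $\psi(t_n+\cdot)$, $e^{i\theta(t_n+\cdot)}$ and $\mu(t_n+\cdot)$ converge locally uniformly, and $\psi(t_n+t)$ converges weakly in $H^1$ for each $t$. The free wave $e^{-itp^2}\psi_+$ tends to zero weakly in $H^1$ and in $L^\infty$. By Propositions \ref{point} and \ref{tight}, the limit is a $\delta$-localized solution. By Theorem \ref{rigid},
$$b(t_n)-e^{i\theta(t_n)}\phi^{\mu_*}\rightharpoonup0,\qquad\mu_*=\lim\mu(t_n).$$
The sequence $b_x(t_n)$ is precompact in $L^2$ by Proposition \ref{tight}. So this convergence holds strongly in $\dot H^1$. It also holds in $L^\infty$, because $\|g\|_\infty^2\le\|g\|_2\|g_x\|_2$. Conservation of energy now gives
$$H(\psi(0))=H(\phi^{\mu_*})+\tfrac12\|\partial_x\psi_+\|_2^2 .$$
By (\ref{dH}), $\mu_*$ does not depend on the sequence. This proves (\ref{concl}) with $\lambda_\infty=\mu_*$. \qed

\section{Estimates on Non-radiating Functions}\label{s4}
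Let $\mathcal B$ be the space of bounded uniformly continuous functions of $t\in\R$. We write $g(x)$ for $g(\cdot,x)$. In this section $\|\cdot\|$ is any translation invariant norm on $\mathcal B$ equivalent to $\|\cdot\|_\infty$. \emph{The constants do not depend on this norm.} This is because a multiplier $\chi(D)$ is a convolution, so its operator norm is at most the $L^1$ norm $\|\check\chi\|_1\le C\|\chi\|_2^{1/2}\|\chi'\|_2^{1/2}$ of its kernel.

Fix an even $\chi_0\in C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$. Put $P_\nu=\chi_0(D/\nu^2)$ and $P_{2\nu}-P_\nu=Q_\nu^++Q_\nu^-$, where the symbol of $Q^\pm_\nu$ is supported in $\nu^2\le\pm\omega\le8\nu^2$. Then $1-P_\nu=\sum_{j\ge0}(Q^+_{2^j\nu}+Q^-_{2^j\nu})$ strongly on $\mathcal B$.

Consider continuous maps $g,F:\R\to\mathcal B$ such that
\begin{equation}\label{class}
Dg+g_{xx}=F,\qquad \|g(x)\|_\infty=O(\jb x^{1/8}),\qquad\|F(x)\|_\infty=O(\jb x^{-15/8}).
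\end{equation}
We call $g$ \emph{non-radiating} if, for all $\chi\in C_c^\infty(0,\infty)$ and both signs,
\begin{equation}\label{volt}
\chi(D)g(x)=\int_x^{\pm\infty}\frac{\sin((y-x)\sqrt D)}{\sqrt D}\,\chi(D)F(y)\,dy .
\end{equation}
The integral converges, since the multiplier has norm $O(\jb{y-x}^{1/2})$.

\begin{lemma}\label{nr}
Assume (\ref{class}). If $g\in L^\infty_tH^1$ and $\sup_t\|g_x\|_{L^2(|x|>R)}\to0$ as $R\to\infty$, then $g$ is non-radiating.
\end{lemma}
\begin{proof}
Let $k=\pm\sqrt D$ and $a(x)=e^{-ikx}\chi(D)(g_x+ikg)$. Then $a'=e^{-ikx}\chi(D)F$ is integrable. Formula (\ref{volt}) at $+\infty$ follows if $a(+\infty)=0$ for both choices of $k$. By translation it is enough to check this at $t=0$, where
$$a(x)|_{t=0}=\int(\Psi g_x-\Psi_xg)\,dt,\qquad \Psi(t,x)=\frac1{2\pi}\int e^{i\omega t\mp i\sqrt\omega x}\chi(\omega)\,d\omega .$$
Average in $x$ against $R^{-1}\zeta(x/R)$, where $\zeta\in C_c^\infty(1,2)$ has integral $1$. The result is
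$$\iint\big(2R^{-1}\zeta(x/R)g_x+R^{-2}\zeta'(x/R)g\big)\Psi\,dx\,dt .$$
The function $\Psi$ is bounded in $L^\infty_tL^2_x$ and decays rapidly in $t$ for $|t|\ge C\jb x$. Hence the average is at most $C\sup_t\|g_x\|_{L^2(x>R)}+C/R$, which tends to zero. The argument at $-\infty$ is the same.
\end{proof}

For non-radiating $g$ and $x\ge0$ we have
\begin{align}
\|Q_\nu^+g(x)\|&\le C\nu^{-1}\int_x^\infty\jb{\nu y}^{1/2}\|Q_\nu^+F(y)\|\,dy,\label{a}\\
\|Q_\nu^-g(x)\|&\le C\nu^{-1}\int_\R e^{-\nu|x-y|/2}\|Q_\nu^-F(y)\|\,dy,\label{b}\\
\|Q_\nu^-g(x)\|&\le Ce^{-\nu x/2}\|g(0)\|+C\int_0^\infty\min(y,\nu^{-1})e^{-\nu|x-y|/2}\|F(y)\|\,dy,\label{c}
\end{align}
and symmetrically for $x\le0$. The first bound follows from (\ref{volt}). For the other two, note that $w=Q^-_\nu g$ is a polynomially bounded solution of $w_{xx}-|D|w=Q_\nu^-F$. It is therefore given by Green's formula on the line, and by the Dirichlet formula on the half line. The Green functions are $\frac12|D|^{-1/2}e^{-|x-y|\sqrt{|D|}}$ and $\frac12\int_{|x-y|}^{x+y}e^{-s\sqrt{|D|}}ds$. On these frequencies $e^{-s\sqrt{|D|}}$ has norm $O(e^{-\nu s/2})$, which gives (\ref{b}) and (\ref{c}).

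\begin{lemma}\label{grow}
There is $\delta_0>0$ with the following property. If $g$ is non-radiating, $\|g(0)\|\le A$, and
$$\|F(x)\|\le A\jb x^{-15/8}+\delta_0\jb x^{-2}\|g(x)\|,$$
then $\|g(x)\|\le CA\jb x^{1/8}$, and $\|(1-P_\nu)g(x)\|\le CA\nu^{-1/2}$ for $\nu\ge1$.
\end{lemma}
\begin{proof}
Let $M=\sup_x\jb x^{-1/8}\|g(x)\|<\infty$ and $A'=A+\delta_0M$, so that $\|F(y)\|\le A'\jb y^{-15/8}$. Fix $x\ge0$ and a small $\epsilon>0$, and put $\nu_0=\epsilon/\jb x$.

Let $\nu\ge\nu_0$. By (\ref{a}), $\|Q^+_\nu g(x)\|\le C_\epsilon A'\nu^{-1/2}\jb x^{-3/8}$. If $x\le1$, then (\ref{b}) gives $\|Q_\nu^-g(x)\|\le CA'\nu^{-2}$. If $x\ge1$, we split the integral in (\ref{c}) at $y=x/2$ and get
$$\|Q^-_\nu g(x)\|\le CA'\big(e^{-\nu x/4}x^{1/8}+\nu^{-2}x^{-15/8}\big).$$
Summing over $\nu=2^j\nu_0$ gives $\|(1-P_{\nu_0})g(x)\|\le C_\epsilon A'\jb x^{1/8}$.

The remaining part $w=P_{\nu_0}g$ satisfies $\|w_{xx}(y)\|\le C\nu_0^2M\jb y^{1/8}+CA'\jb y^{-15/8}$. Compare $w$ with its linear interpolant on $[0,\ell]$, where $\ell=\jb x/\epsilon$:
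\begin{align*}
\|w(x)\|&\le\|w(0)\|+\epsilon\|w(\ell)\|+\int_0^\ell\min(x,y)\|w_{xx}(y)\|\,dy\\
&\le C(A'+\epsilon^{7/8}M)\jb x^{1/8}.
\end{align*}
The same estimates hold for $x\le0$. Thus $M\le C\epsilon^{7/8}M+C_\epsilon(A+\delta_0M)$. Choosing $\epsilon$ and then $\delta_0$ small gives $M\le CA$. The last assertion follows from (\ref{a}) and (\ref{b}).
\end{proof}

A solution of (\ref{NLS}) that is bounded in $H^1$ has $\psi_t$ bounded in $H^{-1}$. By interpolation,
\begin{equation}\label{hold}
|\psi(t+s,x)-\psi(t,x)|\le C|s|^{1/4}.
\end{equation}
So Lemma \ref{nr} shows that, for a $\delta$-localized solution, both $\psi$ and $e^{i\theta}\eta$ are non-radiating.

\begin{lemma}\label{far}
For each integer $j\ge1$ there are $C_j,a_j$ such that every $\delta$-localized solution satisfies
$$\|(1-P_\nu)\psi(x)\|_\infty\le C_j\nu^{-a_j}\jb x^{-j/2},\qquad0<\nu\le1 .$$
\end{lemma}
\begin{proof}
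The case $j=1$ follows from (\ref{loc}). Assume the bound for $j$. Let $N(\psi)=f(|\psi|^2)\psi$, a polynomial of some degree $l\ge5$ in $\psi,\bar\psi$, and let $\psi^\flat=P_{\nu/l}\psi$. The frequencies of $N(\psi^\flat)$ lie in $|\omega|<\nu^2$, and
$$|N(\psi)-N(\psi^\flat)|\le C\jb x^{-2}|\psi-\psi^\flat| .$$
So for $\nu'\ge\nu$ the function $F=V\psi-N(\psi)$ satisfies $\|Q^\pm_{\nu'}F(y)\|_\infty\le C\nu^{-a_j}\jb y^{-2-j/2}$. Insert this in (\ref{a}) and (\ref{b}), and sum over dyadic $\nu'\ge\nu$. This gives the bound for $j+1$, with a larger power of $1/\nu$.
\end{proof}

\section{Proof of Theorem \ref{rigid}}\label{s5}
Suppose that $\delta_n\to0$ and that $\psi_n$ is $\delta_n$-localized with $\eta_n\not\equiv0$. We shall construct a formal breather, which is even if the $\psi_n$ are even. We pass to subsequences freely, take $n$ large, and mostly omit the index $n$. Constants do not depend on $n$.

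\subsection{Estimates at Real Times}
Let
$$\rho=\sup_{t,x}\jb x^{-1/4}|\eta(t,x)|\in(0,C\delta].$$
After a time translation and a change of phase, we may assume that $\theta(0)=0$ and $\|\jb x^{-1/4}\eta(0,\cdot)\|_\infty\ge\rho/2$. Put
$$\lambda_n=\mu(0),\qquad U=(u,v)=(e^{-i\lambda_nt}\psi,e^{i\lambda_nt}\bar\psi),\qquad W=V-f(uv).$$
Then $\lambda_n\to\lambda$, and $U$ solves (\ref{sys}) with $\lambda_n$ in place of $\lambda$.

\begin{lemma}\label{real}
(i) There are $E_1>0$, $\chi_1\in C_c^\infty(E_1,\infty)$ and $x_1$, independent of $n$, such that $|\chi_1(D)U(0,x_1)|\ge c\rho$.

(ii) We have $|\eta|\le C\rho^{2/3}$ and
$$|U(t+s,x)-U(t,x)|\le C\min(|s|^{1/4},\rho^{1/3}\jb s).$$
\end{lemma}
\begin{proof}
(i) By (\ref{geq}) and (\ref{loc}), Lemma \ref{grow} applies to $g=e^{i\theta}\eta$ with $A=C\rho$ and the supremum norm. For fixed $\nu$, the derivatives $\partial_tP_\nu g$ and $\partial_x^2P_\nu g$ are locally $O(\rho)$. Hence $\eta/\rho$ converges locally uniformly to a function $\zeta$, and $|\eta|/\rho\le C\jb x^{1/8}$. Since $1/8<1/4$, our normalization gives $\zeta\ne0$. By (\ref{mod}), $Z=(\zeta,\bar\zeta)$ solves $DZ=\mathcal HZ$. Also $\zeta$ satisfies the orthogonality conditions of (\ref{dec}) with $\mu=\lambda$.

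If $\zeta$ were independent of $t$, then $L_+\Re\zeta=L_-\Im\zeta=0$, and $\zeta$ would decay by (\ref{tails}). So $\zeta$ would be a real multiple of $i\phi$, which orthogonality and nondegeneracy exclude. Thus $\zeta$ has a nonzero frequency, and $Z$ has a positive one. This means that $\chi_1(D)Z(0,x_1)\neq0$ for suitable $\chi_1$ and $x_1$. By (\ref{mod}), $|u-\phi^{\lambda_n}-\eta|\le C\rho^2\jb t^2$, and (i) follows.

(ii) First, $|\eta|\le\min(\rho\jb x^{1/4},C\jb x^{-1/2})\le C\rho^{2/3}$. By (\ref{loc}),
$$\|\eta_x\|_2\le CR^{-1/2}+\|\chi_0(p/2R)\eta_x\|_{L^2(|x|<R)}\le CR^{-1/2}+CR^{3/2}\rho^{2/3}.$$
Taking $R=\rho^{-1/3}$ gives $\|\eta_x\|_2\le C\rho^{1/6}$. Therefore $|H(\psi)-H(\phi^{\mu(t)})|\le C\rho^{1/3}$ for all $t$. Conservation of energy, (\ref{dH}) and (\ref{mod}) give
$$|\mu-\lambda_n|+|\dot\theta-\lambda_n|+|\dot\mu|\le C\rho^{1/3}.$$
Since $u=e^{i(\theta-\lambda_nt)}(\phi^\mu+\eta)$, this and (\ref{hold}) prove (ii).
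\end{proof}

\subsection{Continuation to Complex Times}
Set
$$L=2/E_1,\qquad T=L\log(1/\rho),\qquad X=\rho^{-1/10}.$$
Apply Lemma \ref{far} with $\nu=T^{-1/2}$. For each fixed $\kappa$ and all large $n$ it gives
\begin{equation}\label{far2}
\|(1-P_{T^{-1/2}})\psi(x)\|_\infty\le\rho^{\kappa+1}\jb x^{-1/2}\qquad\text{for }|x|\ge X .
\end{equation}
Choose $\kappa=\kappa_n\to\infty$ so slowly that (\ref{far2}) still holds and $\kappa\le\log\log(1/\rho)$.

A function $a\in\mathcal B$ whose frequencies lie in a compact set is entire, and such functions are dense in $\mathcal B$. For $0\le\tau\le T$ put $|a|_\tau=\sup_{0\le\Im t\le\tau}|a(t)|$. For $g\in\mathcal B$ define
$$\|g\|_\tau=\inf_a\big(|a|_\tau+\rho^{-\kappa}\|g-a\|_\infty\big),$$
the infimum being taken over all such $a$. This is a translation invariant, submultiplicative norm. It is nondecreasing in $\tau$, and $\|g\|_\infty=\|g\|_0\le\|g\|_\tau\le\rho^{-\kappa}\|g\|_\infty$. We use three further properties.
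\begin{enumerate}
\item[(N1)] If the frequencies of $a$ are at most $\Omega$, where $\Omega\ge0$, then $\|a\|_\tau\le|a|_\tau\le e^{\Omega\tau}\|a\|_\infty$. If they are at least $\Omega$, then $\|a\|_\infty\le e^{-\Omega\tau}|a|_\tau$. Both are Bernstein's inequality.
\item[(N2)] If $\chi\in C_c^\infty[-\Omega,\Omega]$ and $\Omega L\le\kappa$, then $|\chi(D)g|_\tau\le\|\check\chi\|_1\|g\|_\tau$. To see this, apply (N1) to $\chi(D)(g-a)$ and use $e^{\Omega T}\le\rho^{-\kappa}$.
\item[(N3)] For $\tau'>\tau$, we have $\|g\|_{\tau'}\le e^{\Omega(\tau'-\tau)}\|g\|_\tau+\rho^{-\kappa}\|g-\mathsf F_\Omega*g\|_\infty$, where $\mathsf F_\Omega$ is the Fej\'er kernel with frequencies in $[-\Omega,\Omega]$. To see this, use $\mathsf F_\Omega*a$ in the infimum.
\end{enumerate}
Define
$$M(\tau)=\max\Big\{\sup_{x\in\R}\jb x^{-1/4}\|u(x)\|_\tau,\ \sup_{|x|\le X}\jb x^2\|v(x)\|_\tau\Big\}.$$
For each $n$ this function is continuous, by (N3) and (\ref{hold}). By Lemma \ref{real}(ii), $M(0)\le M_0$ for a constant $M_0$. By Lemma \ref{real}(i), (N1) and (N2),
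$$c\rho\le e^{-E_1T}|\chi_1(D)U(x_1)|_T\le C\rho^2M(T),$$
so $M(T)\to\infty$. From now on we fix $\tau=\tau_n\in(0,T)$ with $M(\tau)=M_0+1$.

\begin{lemma}\label{imp}
For all $x$, and for $\nu$ larger than a fixed constant,
$$\|u(x)\|_\tau\le C\jb x^{1/8},\quad\|Wu(x)\|_\tau\le C\jb x^{-15/8},\quad\|(1-P_\nu)U(x)\|_\tau\le C\nu^{-1/2}.$$
For $|x|\le X$ we also have $\|v(x)\|_\tau\le C\jb x^{-5/2}$.
\end{lemma}
\begin{proof}
For $|x|\ge X$ we have $|\psi|\le C\delta\jb x^{-1/2}$. The frequencies of $P_{T^{-1/2}}\psi$ lie in $[-2/T,2/T]$. So (\ref{far2}) and (N1) give
$$\|\psi(x)\|_\tau+\|\bar\psi(x)\|_\tau\le C\delta\jb x^{-1/2}\qquad(|x|\ge X).$$
As $\|e^{i\lambda_nt}\|_\tau=1$, the same bound holds there for $v$. For $|x|\le X$ we have $\|uv(x)\|_\tau\le C\jb x^{-7/4}$, by the choice of $\tau$. Since $uv=\psi\bar\psi$, condition (f) gives, for all $x$,
$$\|W(x)\|_\tau\le C\jb x^{-7/2}+C\delta^4\jb x^{-2},\qquad\|Wv(x)\|_\tau\le C\jb x^{-5/2}.$$

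Apply Lemma \ref{grow} to $\psi$, with $F=W\psi$ and the norm $\|g\|=\|e^{-i\lambda_nt}g\|_\tau$. This gives all the assertions about $u$; for large $\nu$ the frequency shift $\lambda_n$ only changes the constant.

Next, $v_{xx}-(\lambda_n+D)v=Wv$. Let $\nu_0^2=\lambda/4$ and $\nu\ge\nu_0$. On the frequencies of $Q_\nu^+$ we have $\lambda_n+\omega\asymp\nu^2$, and on those of $P_{\nu_0}$ we have $\lambda_n+\omega\asymp1$. The proof of (\ref{b}) therefore gives
$$\|P_{\nu_0}v(x)\|_\tau\le C\jb x^{-5/2},\qquad\|Q_\nu^+v(x)\|_\tau\le C\nu^{-2}\jb x^{-5/2}.$$
For the negative frequencies, (N1) and Lemma \ref{real}(ii) give
$$\|Q^-_\nu v(x)\|_\tau\le\|Q^-_\nu v(x)\|_\infty\le C\min(\nu^{-1/2},\rho^{1/3}).$$
The sum of these terms over dyadic $\nu\ge\nu_0$ is at most $C\rho^{1/4}=CX^{-5/2}$. The assertions about $v$ follow.
\end{proof}

\subsection{Passage to the Limit}
\begin{proposition}\label{limit}
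System (\ref{sys}) has a solution $U^*=(u^*,v^*)\ne\Phi$, bounded and uniformly continuous in $t\in\R$, with the following properties. We have $|u^*|\le C\jb x^{1/8}$ and $|v^*|\le C\jb x^{-5/2}$. The function $e^{i\lambda t}u^*$ is non-radiating. The frequencies of $U^*-\Phi$ lie in $[\epsilon_0,\infty)$, where $\epsilon_0=1/(4L)$.
\end{proposition}
\begin{proof}
Let $2\nu_n^2L=\kappa_n$ and $\tilde U=P_{\nu_n}U$. By Lemma \ref{imp},
\begin{equation}\label{approx}
\sup_x\|U(x)-\tilde U(x)\|_\tau\to0 .
\end{equation}
By (N2), the bounds of that lemma on $u$, $v$ and $(1-P_\nu)U$ hold for $\tilde U$ with $|\cdot|_\tau$ in place of $\|\cdot\|_\tau$. For fixed $\nu$, (N2) and the equation also bound $\partial_tP_\nu U$ and $\partial_x^2P_\nu U$. So the functions $\tilde U$ are equicontinuous on the closed strip $0\le\Im t\le\tau$, for $x$ in compact sets.

The bounds of Lemma \ref{imp} are better at infinity than the weights in $M$. Hence the supremum defining $M(\tau)$ is approached at bounded $x$. By (\ref{approx}), there are bounded $x_n$, and $t_n$ in the strip, at which $\jb x^{-1/4}|\tilde u|$ or $\jb x^2|\tilde v|$ exceeds $M_0+\frac12$. At real times and $x=x_n$ these quantities are at most $M_0+o(1)$. Thus
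\begin{equation}\label{nontriv}
|\tilde U(t_n,x_n)-\tilde U(\Re t_n,x_n)|\ge c .
\end{equation}

At real times, Lemma \ref{real}(ii) gives $|\partial_t\tilde U|\le C\nu_n^2\rho^{1/3}\le\rho^{1/4}$. If $\tau_n$ were bounded along a subsequence, (N1) would give $|\partial_t\tilde U|_\tau\le e^{C\kappa}\rho^{1/4}\to0$, contradicting (\ref{nontriv}). So $\tau_n\to\infty$.

Let $|x|\le X$. On the line $\Im t=\tau-1$, Cauchy's estimate gives $|\partial_t\tilde U|\le C\jb x^{1/8}$. Since $\tau\le L\log(1/\rho)$, the three lines theorem yields
$$|\partial_t\tilde U(t,x)|\le C\jb x^{1/8}e^{-\epsilon_0(\tau-\Im t)},\qquad0\le\Im t\le\tau-1 .$$
Integrating in $\Im t$, we get, in the whole strip,
\begin{equation}\label{three}
|\tilde U(t,x)-\tilde U(\Re t,x)|\le C\jb x^{1/8}e^{-\epsilon_0(\tau-\Im t)}.
\end{equation}
By (\ref{nontriv}), $\tau_n-\Im t_n$ is therefore bounded.

Let $s_n=\Re t_n$. Multiply $\psi_n$ by a constant phase so that $\theta(s_n)=\lambda_ns_n$. By Lemma \ref{real}(ii), $\tilde U(s_n+s,x)\to\Phi(x)$ for each real $s$. Define
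$$U^*(t,x)=\lim_n\tilde U(s_n+i\tau_n+t,x),\qquad\Im t\le0,$$
the limit being locally uniform. This function is holomorphic in $\Im t<0$ and obeys the stated bounds. By (\ref{nontriv}) it differs from $\Phi$. By (\ref{three}), $e^{i\epsilon_0t}(U^*-\Phi)$ is bounded in the lower half plane for each $x$. This gives the assertion about its frequencies.

Finally, let $\chi\in C_c^\infty(\R)$. For large $n$ we have $\chi(D)U=\chi(D)\tilde U$. By (\ref{approx}), submultiplicativity and (N2),
$$\big|\chi(D)\big(f(uv)U-f(\tilde u\tilde v)\tilde U\big)(x)\big|_\tau\to0,$$
locally uniformly in $x$. So we may apply $\chi(D)$ to the equation for $U$, continue it to the line $\Im t=\tau$, and pass to the limit. This shows that $U^*$ solves (\ref{sys}). Formula (\ref{volt}) passes to the limit in the same way. Indeed, by Lemma \ref{imp} and (N2), its integrand is dominated on the strip by $C\jb y^{1/2-15/8}$.
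\end{proof}

\subsection{Construction of the Formal Breather}
Let $Z=U^*-\Phi$, and let $\operatorname{sp}Z$ be the closure of the union over $x$ of the frequency supports of $Z(x)$. We have $DZ=\mathcal HZ+G(Z)$, where $G$ is a polynomial in $Z$ without constant or linear terms. We claim that $\operatorname{sp}Z\subset\Sigma$.

We show by induction that $\operatorname{sp}Z\cap[0,j\epsilon_0)\subset\Sigma$. This is trivial for $j=1$. Suppose it holds for $j$. Frequencies add under multiplication and are at least $\epsilon_0$. So the frequencies of $G(Z)$ below $(j+1)\epsilon_0$ lie in $\Sigma$.

Assume that some $E<(j+1)\epsilon_0$ belongs to $\operatorname{sp}Z\setminus\Sigma$. Then there are multipliers $\chi_l$, with supports shrinking to $\{E\}$, such that $Z_l=\chi_l(D)Z$ is nonzero and solves $DZ_l=\mathcal HZ_l$. Multiply by constants and translate in time so that
$$\sup_{t,x}\jb x^{-1/4}|Z_l|=1,\qquad\sup_x\jb x^{-1/4}|Z_l(0,x)|\ge\tfrac12 .$$
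The first component of $e^{i\lambda t}Z_l$ is non-radiating, with $|F|\le Ce^{-c|x|}$. By Lemma \ref{grow} it is $O(\jb x^{1/8})$ uniformly in $l$. If $E>\lambda$, it decays uniformly as $|x|\to\infty$, by (\ref{volt}). The second component is uniformly bounded, by the proof of (\ref{b}).

Hence a subsequence of $Z_l$ converges locally uniformly to a nonzero limit with the single frequency $E$. This limit has the form $e^{-iEt}Y(x)$ with $\mathcal HY=EY$, and $Y$ is admissible by (\ref{tails}). So $E\in\mathcal E\subset\Sigma$, a contradiction. The claim is proved.

For $E\in\Sigma$, choose $\chi$ equal to $1$ near $E$ and vanishing near the rest of $\Sigma$. Then $\chi(D)U^*=e^{-iEt}U_E(x)$ with $U_E=O(\jb x^{1/8})$. We have $U_0=\Phi$, and some $U_E$ with $E>0$ is nonzero. Each frequency of a product involves only finitely many coefficients of the factors, so $\sum e^{-iEt}U_E$ solves (\ref{sys}) formally. For $E>\lambda$, (\ref{volt}) shows that $u_E\to0$ at $\pm\infty$. By (\ref{tails}) and induction on $E$, every $U_E$ is admissible. This is a formal breather, and Theorem \ref{rigid} is proved. \qed

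\section{Proof of Theorem \ref{gen}}\label{s6}
In case (a) let $J=(1,2)$. The potentials that are analytic on no subinterval of $J$ form a residual set in $\mathcal V$ (compare \cite{Mo}). Indeed, let $J'\subset J$ have rational endpoints and let $l\in\mathbb N$. The condition that $|V^{(j)}|\le l^{j+1}j!$ on $J'$ for all $j$ is closed, and it is destroyed by adding a small bump function.

It remains to show that the potentials which are nowhere analytic in $J$ and admit a formal breather form a meagre set. We use $hx$ as the space variable, and call it $x$ again.

\subsection{The Truncated System}
Fix such a potential $V$ and a formal breather. The additive group generated by $\lambda$ and $\mathcal E$ has a basis $\beta\in\R^r$ over $\mathbb Z$. For $K>\lambda$ write
$$\Sigma\cap[0,K]=\{\mathbf n\cdot\beta:\mathbf n\in\mathcal N\},\qquad\lambda=\mathbf n_0\cdot\beta,$$
with $\mathcal N\subset\mathbb Z^r$ finite. From now on $U$ denotes the finite family $(U_E)_{E\le K}$. It solves the closed system
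\begin{equation}\label{trunc}
\mathcal F:=-h^2U''+(V+\Lambda)U-N(U)=0 .
\end{equation}
Here $N(U)$ lists the coefficients of $f(uv)U$. The diagonal matrix $\Lambda$ multiplies $u_E$ by $\lambda-E$ and $v_E$ by $\lambda+E$.

Choose a rational $\sigma>0$ smaller than $\alpha$, than the decay rates of these $U_E$, and than $h^{-1}\sqrt{\lambda-E}$ for all $E\in\Sigma$ with $E<\lambda$. Let each component of $U$ range over $(\cosh\sigma x)^{-1}H^2$. For the component $u_\lambda$, if present, enlarge this space by two smooth functions, equal to $1$ and to $\operatorname{sgn}x$ for $|x|\ge1$. Call the resulting space $\mathcal X$.

We index the components by $\mathcal N$, and let $h$, $\beta$ and the coefficients of $f$ vary. Every monomial of $N$ contains a factor $v_E$. Hence $\mathcal F$ is a continuous polynomial map of these parameters, of $V\in e^{-\alpha|x|}L^\infty$ and of $U\in\mathcal X$, with values in $(\cosh\sigma x)^{-1}L^2$. The map is determined by $\deg f$, $r$, $\mathcal N$, $\mathbf n_0$ and $\sigma$. So only countably many maps $\mathcal F$ arise.

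At our formal breather, $\mathcal L=\partial_U\mathcal F$ is triangular with respect to the order of the frequencies. Its diagonal blocks are the formally symmetric operators
$$\mathcal L_E=\operatorname{diag}(1,-1)(\mathcal H-E).$$
It is a compact perturbation of $-h^2\partial_x^2+\Lambda$. Hence $\mathcal L$ is Fredholm, and $\mathcal L_E$ has index $0$ for $E\le\lambda$ and index $-2$ for $E>\lambda$. Only blocks with $E\in\mathcal E\cup\{0\}$ can have a kernel. So
$$\dim\ker\mathcal L\le\sum_E\dim\ker\mathcal L_E\le d_0:=4(|\mathcal E|+1),$$
and $d_0$ does not depend on $K$.

Let $\mathcal C$ be the annihilator of the range of $\mathcal L$ for the bilinear pairing. Then $\dim\mathcal C\ge2n_K$, where $n_K$ is the number of points of $\Sigma\cap(\lambda,K]$. Each $w=(w_E^u,w_E^v)_{E\le K}\in\mathcal C$ solves
\begin{equation}\label{adj}
h^2w''=(V+\Lambda)w-N'(U)^Tw .
\end{equation}

\subsection{Separation of Frequencies}
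\begin{lemma}\label{sep}
If $w\in\mathcal C$ and $w\cdot U=0$ on $J$, then $w^u_Eu_E=w^v_Ev_E=0$ on $J$ for every $E>0$.
\end{lemma}
\begin{proof}
Put $\xi=(U,w)$, $\pi=\xi'$ and $y=(\xi,\pi)$. Equations (\ref{trunc}) and (\ref{adj}) take the form $y'=X_0(y)+V(x)X_1(y)$, with the polynomial vector fields
$$X_1=h^{-2}\xi\cdot\partial_\pi,\qquad X_0=\mathsf T+h^{-2}\mathsf B+\sum_{j\ge2}\mathsf Y_j,\qquad\mathsf T=\pi\cdot\partial_\xi,\quad\mathsf B=\Lambda\xi\cdot\partial_\pi .$$
Here $\mathsf Y_j=Y_j(\xi)\cdot\partial_\pi$, and $Y_j$ is homogeneous of degree $2j+1$.

Let $\mathfrak I$ be the ideal of polynomials that vanish along $y(x)$, $x\in J$. If $G\in\mathfrak I$, then $X_0G+VX_1G=0$ along $y$. Suppose $X_1G\neq0$ on some subinterval. There $V=-X_0G/X_1G$, so $y$ solves an autonomous analytic equation, and $V$ is analytic. This is excluded. Hence $X_0$ and $X_1$ both preserve $\mathfrak I$.

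The vector fields preserving $\mathfrak I$ form a Lie algebra. It contains
$$\mathsf Z=h^2[X_1,X_0]=\xi\cdot\partial_\xi-\pi\cdot\partial_\pi .$$
We have $[\mathsf Z,\mathsf T]=-2\mathsf T$, $[\mathsf Z,\mathsf B]=2\mathsf B$ and $[\mathsf Z,\mathsf Y_j]=(2j+2)\mathsf Y_j$. These eigenvalues are distinct, so the Lie algebra contains $\mathsf T$ and $\mathsf B$ separately. Now
$$\mathsf B\mathsf T(w\cdot\Lambda^lU)=2\,w\cdot\Lambda^{l+1}U .$$
By induction, $w\cdot\Lambda^lU=0$ on $J$ for all $l\ge0$. For $E>0$ the eigenvalues $\lambda\mp E$ of $\Lambda$ are simple, and the lemma follows.
\end{proof}

\begin{lemma}\label{rank}
The dimension of $\{w\cdot U|_J:w\in\mathcal C\}$ tends to infinity with $K$.
\end{lemma}
\begin{proof}
Call $E$ \emph{active} if $U_E\not\equiv0$ on $J$. Suppose that only finitely many $E$ are active. Choose a subinterval on which each $u_E$ and each $v_E$ either vanishes identically or has no zeros. Let $E_u$ and $E_v$ be the top frequencies of $u$ and $v$ there. The first nonzero $U_E$ with $E>0$ solves a homogeneous linear equation, so it vanishes on no interval. Thus $E_u+E_v>0$. Then $f(uv)u$ has a nonzero coefficient at the frequency $(E_u+E_v)\deg f+E_u>E_u$, which contradicts (\ref{sys}). So the number $a_K$ of active $E\in(\lambda,K]$ tends to infinity.

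Next, $B=f'(\phi^2)\phi^2$ vanishes identically on no subinterval of $J$. Otherwise $\phi$ would be a nonzero constant there, and $V$ would be constant there. Since $B$ couples the two components, neither component of a nonzero solution of $\mathcal L_Ee=0$ vanishes on a subinterval of $J$.

Let $\mathcal C_0=\{w\in\mathcal C:w\cdot U=0\text{ on }J\}$, and let $0\ne w\in\mathcal C_0$. By triangularity, its nonzero component $w_E$ of highest frequency annihilates the range of $\mathcal L_E$. In particular $\mathcal L_Ew_E=0$. By Lemma \ref{sep} and the preceding paragraph, $E$ is zero or not active. Filtering $\mathcal C_0$ by the highest frequency, we obtain $\dim\mathcal C_0\le d_0+2(n_K-a_K)$. Hence $\dim\mathcal C/\mathcal C_0\ge2a_K-d_0$.
\end{proof}

\subsection{Transversality}
Choose $K$ so that the dimension in Lemma \ref{rank} exceeds $2d_0+r+\deg f$. We apply the Lyapunov--Schmidt reduction near our zero of $\mathcal F$, whose potential we now call $V^0$. It turns $\mathcal F=0$ into a smooth equation $\Gamma(V,q)=0$ with values in $\mathcal C^*$. The variable $q\in\R^l$ consists of $h$, $\beta$, the coefficients of $f$, and the component of $U$ in $\ker\mathcal L$. So $l\le2d_0+r+\deg f$.

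At the base point, the derivative of $\Gamma$ in a real direction $W\in C_c^\infty(J)$ is the functional $w\mapsto\int W\,w\cdot U$. By the choice of $K$, this derivative has real rank at least $l+1$. So there are $W_0,\dots,W_l\in C_c^\infty(J)$, and $l+1$ real components $\Gamma_0$ of $\Gamma$, such that
$$s\mapsto\Gamma_0\Big(V+\sum s_jW_j,\,q\Big)$$
has an invertible derivative at the base point. By the implicit function theorem, its small zeros are given by a smooth function $s=s(V,q)\in\R^{l+1}$.

Let $\mathcal Q$ be a small closed ball around the base value of $q$. Consider the set of $V$ near $V^0$ with $\Gamma_0(V,q)=0$ for some $q\in\mathcal Q$. It is relatively closed. It has empty interior, because $s(V,\mathcal Q)$ is a null set in $\R^{l+1}$ for each $V$. Thus our zero of $\mathcal F$ has a neighbourhood in which all zeros project into a nowhere dense subset of $\mathcal V$.

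The domain of each $\mathcal F$ is a separable metric space, so countably many such neighbourhoods cover all the zeros with this property. There are countably many maps $\mathcal F$, and each formal breather for a potential nowhere analytic in $J$ gives such a zero. Theorem \ref{gen} follows. \qed

\begin{remark}\label{even}
Suppose that the potentials and $\phi$ are even. Take $J\subset(0,\infty)$ and use even variations supported in $\bar J\cup(-\bar J)$. In the definition of $\mathcal C_0$, replace $w\cdot U$ by $(w\cdot U)(x)+(w\cdot U)(-x)$. Apply the proof of Lemma \ref{sep} to the doubled system for $\xi(x)$ and $\xi(-x)$. It gives
$$w^u_E(x)u_E(x)+w_E^u(-x)u_E(-x)=0\qquad\text{on }J,$$
and likewise for $v_E$. For $E>\lambda$ the operator $\mathcal L_E$ has index $-1$ in each parity class. So the annihilator of its range contains a nonzero even and a nonzero odd element. If both were top components of elements of $\mathcal C_0$, then $U_E$ would vanish on $J$. Hence $\dim\mathcal C/\mathcal C_0\ge a_K-d_0$, and the rest of the proof is unchanged.
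\end{remark}

\appendix
\section{Proof of Lemma \ref{free}}\label{app}
For $s>0$, the operators $m(p)e^{isp^2}$ and $m(-p)e^{-isp^2}$ are convolutions with $\mathcal K(s,\cdot)$ and its complex conjugate, where
$$\mathcal K(s,\xi)=\frac1{2\pi}\int e^{i(k\xi+k^2s)}m(k)\,dk .$$
By van der Corput's lemma, $|\mathcal K|\le Cs^{-1/2}$. If $\xi\ge-s$, the derivative of the phase is at least $\max(\xi+2s,ks)$ for $k\ge1$. Each integration by parts then gains a factor $k^{-1}(\xi+2s)^{-1}$. Therefore
\begin{equation}\label{kern}
|\mathcal K|+|\partial_\xi\mathcal K|\le C_N(\xi+2s)^{-N}\qquad(\xi\ge-s,\ N\ge3).
\end{equation}

\emph{Proof of (i).} We use the Strichartz estimate $\|e^{-itp^2}\varphi\|_{L^4L^\infty}\le C\|\varphi\|_2$. Subtracting the Duhamel integral of $F_1$, we may assume that $F_1=0$. Extend $F_2$ by zero to all times. Extend $g$ by the free evolution, so that $g=e^{-itp^2}g_+$ for $t\ge T$ and $g=e^{-itp^2}g_-$ for $t\le0$. Let
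$$b=g-e^{-itp^2}(1_{p>0}\,g_++1_{p<0}\,g_-).$$
The subtracted wave has $L^4L^\infty$ norm at most $CA$. The function $b$ solves the same equation as $g$, and $\|b\|_{L^\infty L^2}\le CA$. For $t\ge T$ it is a free wave with $p<0$, and for $t\le0$ it is a free wave with $p>0$. Hence $\|b(t)\|_{L^2(x>0)}\to0$ as $t\to\pm\infty$.

By symmetry it suffices to show that $|b|\le CAR^{-1/2}$ for $R\le x\le2R$. The scaling $b\mapsto R^{1/2}b(R^2t,Rx)$ preserves the mass and the bound $|F_2|\le A|x|^{-5/2}$. So we may take $R=1$.

Let $\chi$ be smooth, with $\chi=0$ for $x\le\frac14$ and $\chi=1$ for $x\ge\frac12$. Then
$$(i\partial_t+\partial_x^2)(\chi b)=G:=\chi F_2+2(\chi'b)_x-\chi''b,$$
and $\chi b\to0$ in $L^2$ as $t\to\pm\infty$. Duhamel's formula from $\pm\infty$ gives
$$m(\pm p)(\chi b)(t)=\pm i\int_0^\infty m(\pm p)e^{\pm isp^2}G(t\pm s)\,ds .$$
Let $1\le x\le2$ and $y\ge\frac14$. Use $|\mathcal K|\le Cs^{-1/2}$ for $s\le y$ and (\ref{kern}) for $s\ge y$. This gives $\int_0^\infty|\mathcal K(s,x-y)|\,ds\le Cy^{1/2}$. So $\chi F_2$ contributes at most $CA\int_{1/4}^\infty y^{-2}dy$.

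The other two terms of $G$ are supported where $x-y\ge\frac12$. There $\int_0^\infty(|\mathcal K|+|\partial_\xi\mathcal K|)\,ds\le C$ by (\ref{kern}), so they contribute at most $CA$. Finally, $(1-m(p)-m(-p))\chi b$ has frequencies $|p|\le2$, so it is bounded by $C\|b\|_2$. This proves (i).

\emph{Proof of (ii).} The kernel of $m(p/\epsilon)e^{isp^2}$ is $\epsilon\mathcal K(\epsilon^2s,\epsilon(x-y))$. Split the variable $y$ at $(R+\epsilon s)/2$. To the right of this point, the weight $\jb y^{-2}$ is at most $C(1+R+\epsilon s)^{-2}$. To the left of it, and for $x>R$, we have $\epsilon(x-y)\ge(\epsilon R-\epsilon^2s)/2$. So (\ref{kern}), Young's inequality and the trivial bound $1$ show that this part has norm at most $C(1+\epsilon R+\epsilon^2s)^{-4}$. Integrating both bounds in $s$ gives $I(\epsilon,R)$. The other sign follows by complex conjugation. \qed

\end{document}
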